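\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\nm}[2]{\|#1\|_{X^{#2}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\smallskip}

\title{From sampling noise to the unstable manifold of the Vlasov equation:\\
the mean-field limit at the breakdown of chaos}
\author{Claude}
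\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ Newtonian particles in mean-field interaction, sampled independently
from a linearly unstable homogeneous equilibrium of the Vlasov equation. We determine
up to $O(1)$ the time at which propagation of chaos breaks down. If $\lambda$ is the
largest growth rate and the dominant roots are simple, this time is $\log N/(2\lambda)$.
We also identify the limit past that time: it is a random solution on the unstable
manifold of the equilibrium, with Gaussian amplitudes read off the initial sample.
When one mode dominates, the particles follow a single Vlasov solution, shifted in
space by a uniform variable and in time by a Gumbel variable. The dynamics contains
no noise. The results cover bounded forces of bounded variation, among them the exact
one-dimensional Coulomb force, and the Coulomb force of either sign with a
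polynomially small softening in higher dimension. The proof controls, along each
trajectory, the likelihood ratio with respect to a Vlasov solution fitted to finitely
many moments of the sample.
\end{abstract}

\section*{R\'esum\'e}
Nous \'etudions $N$ particules newtoniennes en interaction de champ moyen, tir\'ees
ind\'ependamment selon un \'equilibre homog\`ene instable de l'\'equation de Vlasov.
Nous d\'eterminons \`a $O(1)$ pr\`es le temps auquel le chaos cesse de se propager,
ainsi que la limite au-del\`a de ce temps. Celle-ci est une solution al\'eatoire
port\'ee par la vari\'et\'e instable, dont les amplitudes sont gaussiennes.

\section{Introduction}

This article concerns the system of $N$ classical particles $Y^i=(X^i,V^i)$ in
$\T^d\times\R^d$, where $\T=\R/2\pi\Z$, governed by
\begin{equation}\label{newton}
\dot X^i_t=V^i_t,\qquad \dot V^i_t=\frac1N\sum_{j\ne i}K_N(X^i_t-X^j_t),\qquad
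\mu^N_t:=\frac1N\sum_{i=1}^N\delta_{Y^i_t}.
\end{equation}
Here $K_N$ is either a fixed force $K$ or a softened version of it. If the initial
phases are independent with a common law, one expects $\mu^N_t$ to be close, for large
$N$, to the corresponding solution of the Vlasov equation
\begin{equation}\label{vlasov}
\partial_t g+v\cdot\nabla_x g+(K*g)\cdot\nabla_v g=0,\qquad
(K*g)(x):=\int K(x-x')\,g(dx',dv').
\end{equation}
This property, known as propagation of chaos, was proved for Lipschitz forces by Braun
and Hepp \cite{BH} and Dobrushin \cite{Do}. Much of the later work aims at rougher
forces. We refer to Hauray \cite{Ha} for the one-dimensional Coulomb force, to Hauray
and Jabin \cite{HJ} for mild singularities, to Jabin and Wang \cite{JW} for bounded
forces, and to Bresch, Duerinckx and Jabin \cite{BDJ} for square integrable ones. The
softened three-dimensional Coulomb force is treated by Lazarovici and Pickl \cite{LP}
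and by Feistl-Held and Pickl \cite{FP}. Very recently, Duerinckx and Jabin
\cite{DJ1,DJ2} reached the exact Coulomb force in the plane, and He and Lin
\cite{HL1,HL2} reached it in dimension three for short times.

These results are stated on bounded time intervals, and one may ask for how long the
approximation really holds. For Lipschitz or bounded forces the known error bounds have
the form $N^{-1/2}e^{Ct}$, where $C$ is a Gronwall constant with no dynamical meaning.
Near a stable equilibrium much longer times can be reached, see Caglioti and Rousset
\cite{CR} and Duerinckx and Saint-Raymond \cite{DS}. Near an equilibrium which is
unstable in the sense of Penrose \cite{Pe}, such as two counter-streaming beams, the
expected scenario is that the sampling noise seeds the unstable modes and becomes
macroscopic after a time of order $\log N$, see for instance Jain, Bouchet and Mukamel
\cite{JBM}. The closest rigorous result we know of is due to Han-Kwan and Nguyen
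\cite{HN}. For $C^2$ potentials, and for the Coulomb potential in dimension one, they
exhibit some initial configurations which become unstable in a time of order $\log N$.
This leaves open when an independent sample leaves the equilibrium, and what it does
afterwards. Our objective is to answer both questions.

\medskip
Our first contribution is a quantitative mean-field estimate which remains valid when
the instability has become macroscopic. We compare the particles with a smooth Vlasov
solution whose initial datum shares finitely many moments with the sample. For a
bounded force, the error is $N^{-1/2+\varepsilon}$ during the whole growth phase and
for a time of order one after it. Up to $\varepsilon$, this is the size of the error at
time zero.

Our second contribution is the identification of the limit. There is an explicit time
$t_N$, equal to $\log N/(2\lambda)$ when the dominant roots of the dispersion relation
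are simple, such that $\mu^N_{t_N+s}$ is close to a solution $f^{A^N}_s$ of
\eqref{vlasov} which emanates from the equilibrium at $s=-\infty$. The amplitude $A^N$
is a linear statistic of the initial sample, hence asymptotically Gaussian. If these
solutions are global, the marginals are close in total variation to the corresponding
mixtures of product measures. Multiple and non-real roots are allowed.

Our third contribution concerns the onset of the instability. We show that the exit time
from a small neighbourhood of the equilibrium is $t_N+O(1)$ in probability. When one mode
dominates, only two random quantities survive in the limit: a Gumbel delay and a uniform
spatial phase.

\medskip
Let us describe the method and its origins. The central quantity is the logarithm of
the likelihood ratio between the $N$-particle law and a product of Vlasov solutions.
Its time derivative is the quadratic expression on which the relative entropy method of
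Jabin and Wang \cite{JW} rests, and its limit on short intervals is described in
\cite{DJ2}. We estimate it along trajectories rather than in expectation, using the
inequality of Gin\'e, Lata\l a and Zinn \cite{GLZ} for $U$-statistics. It then appears
that the high frequencies of the force contribute an arbitrarily small growth rate.
The finitely many low frequencies are handled by testing backward solutions of free
transport along the empirical measure, which leads to Volterra equations. This is how
the Gronwall constant gets replaced by the true growth rate. At the level of
\eqref{vlasov}, our estimates follow the usual pattern of nonlinear instability proofs,
as in Guo and Strauss \cite{GS} and Grenier \cite{Gr}. The unstable manifold was studied
formally by Crawford \cite{Cr}, and rigorously for the Euler equations by Lin and Zeng
\cite{LZ}. The picture of a Gaussian seed followed by deterministic motion is familiar
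for small diffusions near a repelling point \cite{Da,Ba} and for Glauber dynamics with
Kac potentials \cite{DOPT}. In those models the noise acts at all times, while in
\eqref{newton} all the randomness lies in the initial datum.

Two restrictions should be kept in mind. The equilibrium is spatially homogeneous, and
for $d\ge2$ the Coulomb force has to be softened at a scale $N^{-\beta}$ with
$0<\beta<1/(3d-5)$. We do not treat the exact Coulomb force in these dimensions.

\medskip
Section \ref{sec:prelim} collects the tools that we need. The assumptions and the
results are stated in Section \ref{sec:results}. Section \ref{sec:pde} is devoted to the
Vlasov equation and Section \ref{sec:particles} to the particle system. Two technical
lemmas are proved in the Appendix.

\subsection*{Notations:}
We write $y=(x,v)$, $\la v\ra=(1+|v|^2)^{1/2}$ and $\la\nu,\varphi\ra=\int\varphi\,d\nu$.
The Lebesgue measure $dx$ on $\T^d$ is normalized to have mass one, and densities are
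identified with measures. We set
\[
\widehat K(k)=\int Ke^{-ik\cdot x}dx,\qquad \widehat f(\eta)=\int fe^{-i\eta\cdot v}dv,
\qquad \mathcal LS(z)=\int_0^\infty e^{-zt}S(t)\,dt,
\]
and $(G\star S)(t)=\int_0^tG(t-s)S(s)\,ds$. For $k\in\Z^d\setminus\{0\}$, $t\ge0$ and
$\re z>0$, let
\[
\psi_{k,t}(y)=e^{-ik\cdot(x+tv)},\qquad
\chi_{k,z}(y)=\int_0^\infty e^{-zt}\psi_{k,t}(y)\,dt=\frac{e^{-ik\cdot x}}{z+ik\cdot v}.
\]
Fix a sequence $(\zeta_j)_{j\ge1}$ which is uniformly dense in the set of compactly
supported $1$-Lipschitz functions bounded by one. The distance
$\dist(\mu,\mu')=\sum_j2^{-j}|\la\mu-\mu',\zeta_j\ra|$ comes from a norm on finite signed
measures, and it metrizes the weak convergence of probability measures.

A sequence of events has \emph{overwhelming probability} if the complements have
probability $O(N^{-q})$ for every $q$. The constants $C,c>0$ do not depend on $N$ and may
change from one occurrence to the next. The number $N$ is always taken large enough.

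\section{Preliminaries: classical solutions, Volterra equations and concentration}
\label{sec:prelim}

\subsection{Classical solutions near a homogeneous state}

For $n\ge0$, let $X^n$ be the weighted $W^{n,\infty}$ space with norm
$\nm un=\max_{|\alpha|\le n}\|\la v\ra^{d+2}\partial_y^\alpha u\|_{L^\infty}$. Let
$f=f(v)\in X^3$, and let $J\in L^1(\T^d;\R^d)$ have zero mean. Then $g=f+u$ solves
\eqref{vlasov} with the force $J$ if and only if
\begin{equation}\label{pert}
\partial_tu+v\cdot\nabla_xu+(J*u)\cdot\nabla_v(f+u)=0.
\end{equation}
Since $\|J*u\|_{W^{n,\infty}}\le C\|J\|_{L^1}\nm un$, the method of characteristics gives
the following classical facts. Equation \eqref{pert} is locally well posed in $X^2$. If
$u,u'$ are solutions with forces $J,J'$, then, in the time-integrated sense,
\begin{align}
\Big|\frac d{dt}\nm un\Big|&\le C(1+\nm u1)\nm un,\qquad n=0,1,2,\label{tame}\\
\frac d{dt}\nm{u-u'}0&\le C(1+\nm u1+\nm{u'}1)^2\big(\nm{u-u'}0+\|J-J'\|_{L^1}\big).
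\label{stab}
\end{align}
Here $C$ depends only on $f$ and on a bound for the $L^1$ norms of the forces. In
particular, a solution can be continued as long as it remains bounded in $X^1$.

\subsection{Volterra equations}

The next lemma is a standard consequence of the Paley--Wiener theorem. We need to keep
track of the constant, so we prove it in Appendix \ref{app:volterra}.

\begin{lem}\label{lem:volterra}
Let $\gamma>0$ and $G\in L^\infty(\R_+;\mathbb C)$. Assume that $D=1-\mathcal LG$ has no
zero on the line $\re z=\gamma$. Let $|S(t)|\le\sigma e^{\gamma t/2}$, and let $r$ solve
$r=S+G\star r$. Then
\[
\Big|r(t)-\sum_{D(z_0)=0,\ \re z_0>\gamma}\operatorname*{Res}_{z=z_0}
\frac{e^{zt}\mathcal LS(z)}{D(z)}\Big|\le C\sigma e^{\gamma t},\qquad t\ge0,
\]
where $C$ depends only on $G$ and $\gamma$. If $\mathcal LS/D$ has no pole in
$\{\re z>\gamma\}$, then $C$ depends only on $\gamma$, on an upper bound for
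$\|G\|_{L^\infty}$ and on a lower bound for $\inf_{\re z=\gamma}|D(z)|$.
\end{lem}

\subsection{Concentration under a product measure}

In this subsection $Y^1,\dots,Y^N$ are independent with density $g$, and
$\nu=N^{-1}\sum_i\delta_{Y^i}-g$. Let $h\ge1$. By Bernstein's inequality, for every
bounded $\varphi$,
\begin{equation}\label{bernstein}
|\la\nu,\varphi\ra|\le C\|\varphi\|_{L^2(g)}(h/N)^{1/2}+C\|\varphi\|_\infty\,h/N
\end{equation}
outside an event of probability $Ce^{-h}$. We also use the following quadratic analogue.

\begin{prop}[\cite{GLZ}; \cite{HR}, Theorem 3.4]\label{prop:GLZ}
Let $\phi$ be a bounded symmetric real kernel such that $\la g,\phi(y,\cdot)\ra=0$ for
all $y$. Denote by $\|\phi\|_{\rm op}$ its norm as an operator on $L^2(g)$. There is an
absolute constant $C$ such that, outside an event of probability $Ce^{-h}$,
\[
\Big|\sum_{i\ne j}\phi(Y^i,Y^j)\Big|\le C\Big(N\|\phi\|_{L^2(g\otimes g)}h^{\frac12}
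+N\|\phi\|_{\rm op}h+N^{\frac12}\sup_y\|\phi(y,\cdot)\|_{L^2(g)}h^{\frac32}
+\|\phi\|_\infty h^2\Big).
\]
\end{prop}

We apply it in the form below, which is derived in Appendix \ref{app:quad}. What matters
for us is that the term linear in $h$ involves only the $L^1$ norm of the force.

\begin{lem}\label{lem:quad}
Let $J:\T^d\to\R^d$ and $w:\T^d\times\R^d\to\mathbb C^d$ be bounded, and assume that
$\sup_x\int(1+|w|^2)g\,dv\le Q$. Outside an event of probability $Ce^{-h}$, one has
\[
N|\la\nu,w\cdot(J*\nu)\ra|\le CQ\|J\|_{L^1}h+CQ\|w\|_\infty\Big(|J(0)|
+\|J\|_{L^2}h^{\frac12}+\frac{\|J\|_{L^2}h^{\frac32}}{\sqrt N}
+\frac{\|J\|_\infty h^2}N\Big),
\]
where $C$ is an absolute constant.
\end{lem}

\section{Overview, assumptions and main results}\label{sec:results}

\subsection{Assumptions and the dispersion relation}

The initial phases $Y^1_0,\dots,Y^N_0$ are independent with density $f=f(v)$. Set
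\[
\Lambda_N=1+\|K_N\|_{L^2}^2,\qquad
D_k(z)=1+ik\cdot\widehat K(k)\int\frac{f(v)\,dv}{(z+ik\cdot v)^2}\quad(\re z>0).
\]
The following assumptions are in force from now on.

\begin{itemize}
\item[\textbf{(HK)}] The forces $K\in L^1(\T^d;\R^d)$ and
$K_N\in L^\infty\cap BV(\T^d;\R^d)$ have zero mean. For some $c_0\in(0,1]$,
\[
\|K_N-K\|_{L^1}\le CN^{-c_0},\qquad \|K_N\|_\infty\,\Lambda_N^2\le CN^{1-c_0}.
\]
\item[\textbf{(HF)}] The probability density $f\in C^3(\R^d)$ is positive. It satisfies
$|\nabla\log f|\le C\la v\ra$, and $|\partial^\alpha f|\le Ce^{-c|v|^2}$ for
$|\alpha|\le3$.
\item[\textbf{(HU)}] For some $k\ne0$, the function $D_k$ has a zero in $\{\re z>0\}$.
\end{itemize}

We choose a bounded Borel representative of $K_N$ with $K_N(0)=0$, so that the force on
particle $i$ is $(K_N*\mu^N_t)(X^i_t)$. The vector field of \eqref{newton} is locally of
bounded variation, divergence free and of linear growth. By Ambrosio's theorem \cite{Am},
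it generates a flow, defined for almost every initial datum, which preserves the Lebesgue
measure. The $BV$ assumption on $K_N$ serves no other purpose.

\begin{remark}\label{rem:examples}
Assumption (HK) holds with $K_N=K$ for every $K\in L^\infty\cap BV$ of zero mean. This
includes the Coulomb force $\widehat K(k)=-i\alpha k/|k|^2$, $\alpha\in\R$, in dimension
one. For $d\ge2$, mollify the Coulomb force at scale $r=N^{-\beta}$. Then
$\|K_N\|_\infty\le Cr^{1-d}$ and $\Lambda_N\le Cr^{2-d}\log N$, so (HK) holds for
$0<\beta<1/(3d-5)$. This means $\beta<1$ in the plane and $\beta<1/4$ in space.
Assumption (HF) holds for every finite mixture of Maxwellians.
\end{remark}

One has $D_k=1-\mathcal LG_k$, where
\[
G_k(t)=-it\,k\cdot\widehat K(k)\,\widehat f(tk).
\]
As $|\widehat f(\eta)|\le C\la\eta\ra^{-3}$, we have $\|G_k\|_{L^\infty}\le C$ and
$\|G_k\|_{L^1}\le C/|k|$. Moreover $D_k(z)\to1$ as $|z|\to\infty$. Hence, for each
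$\gamma>0$, only finitely many pairs $(k,z)$ satisfy $D_k(z)=0$ and $\re z\ge\gamma$.

Let $\lambda>0$ be the largest real part of a zero, and let $p+1$ be the largest
multiplicity of a zero on the line $\re z=\lambda$. Let $\mathcal Z$ be the finite set of
pairs $(k,z)$ such that $z$ is a zero of $D_k$ with real part $\lambda$ and multiplicity
$p+1$. It is invariant under $(k,z)\mapsto(-k,\bar z)$. We define $\Theta$ and the
\emph{breakdown time} $t_N$ by
\[
\Theta(t)=(1+t)^pe^{\lambda t},\qquad\Theta(t_N)=\sqrt N,\qquad\text{so that}\quad
t_N=\frac{\log N}{2\lambda}-\frac p\lambda\log\log N+O(1).
\]
We shall often use that $\Theta(s)\le e^{-\lambda(t-s)}\Theta(t)$ for $0\le s\le t$.

\subsection{The unstable manifold}

Let $\mathbb A$ be the real vector space of families $A\in\mathbb C^{\mathcal Z}$ such that
$A_{-k,\bar z}=\overline{A_{k,z}}$. Each $A\in\mathbb A$ defines a growing solution of the
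linearized equation,
\[
u^A_s(x,v)=-\sum_{(k,z)\in\mathcal Z}A_{k,z}\,e^{zs+ik\cdot x}\,
\frac{\widehat K(k)\cdot\nabla f(v)}{z+ik\cdot v}.
\]
To a finite real measure $u$ and a time $t$ we associate the amplitude
$\mathcal A_t(u)\in\mathbb A$ given by
\[
\mathcal A_t(u)_{k,z}=t^pe^{zt}\,m_{k,z}\la u,\chi_{k,z}\ra,\qquad
m_{k,z}=\frac{p+1}{D_k^{(p+1)}(z)}.
\]

\begin{prop}\label{prop:manifold}
For every $A\in\mathbb A$, equation \eqref{vlasov} has a unique maximal $X^2$ solution
$(f^A_s)_{-\infty<s<T(A)}$ such that $\nm{f^A_s-f}2=O(e^{\lambda s})$ and
$\nm{f^A_s-f-u^A_s}0=O(e^{2\lambda s})$ as $s\to-\infty$. It consists of probability
densities. There are $C,\delta_*>0$ such that, whenever $|A|e^{\lambda s}\le\delta_*$, one
has $s<T(A)$ and
\begin{equation}\label{manifold}
\nm{f^A_s-f}2\le C|A|e^{\lambda s},\qquad\nm{f^A_s-f-u^A_s}0\le C|A|^2e^{2\lambda s}.
\end{equation}
\end{prop}

\begin{remark}\label{rem:global}
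If $K\in L^\infty\cap BV$, then $T\equiv+\infty$. Indeed, the field is bounded by
$\|K\|_\infty$, so the $X^0$ norm is locally bounded in time. Then
$\|\nabla(K*f^A)\|_\infty\le C\|K\|_{BV}\nm{f^A}0$ gives a local bound on the $X^1$ norm.
For the global theory of the Coulomb force on $\T^3$ we refer to \cite{BR,Pa}. We keep
$T(A)$ in the statements, so that nothing below depends on that theory.
\end{remark}

\subsection{Three results on the particle system \eqref{newton}}

We begin with the quantitative estimate.

\begin{theorem}\label{thm:track}
Let $\varepsilon\in(0,c_0/2]$. There are an integer $m$ and real functions
$\varphi^N=(\varphi^N_1,\dots,\varphi^N_m)$, centred and orthonormal in $L^2(f)$ and
bounded in $C^2_b$ uniformly in $N$, with the following property.

Let $a^N\in N^{-2}\Z^m$ be obtained by rounding down the coordinates of
$\la\mu^N_0,\varphi^N\ra$. For $a\in\R^m$, let $g^a$ solve \eqref{vlasov} with the force
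$K_N$ and the datum $f(1+a\cdot\varphi^N)$. Given $B\ge1$, let $T_B(a)$ be the largest
$t\le t_N+B$ such that $\nm{g^a-f}2\le B$ on $[0,t]$. Then, with overwhelming
probability, either $|a^N|>BN^{-1/2}$ or, for all $t\le T_B(a^N)$,
\begin{equation}\label{track}
\sum_{i=1}^N\log\frac{f(V^i_0)}{g^{a^N}_t(Y^i_t)}\le\Lambda_N^2N^\varepsilon
\qquad\text{and}\qquad
\dist\big(\mu^N_t,g^{a^N}_t\big)\le\Lambda_NN^{-\frac12+\varepsilon}.
\end{equation}
Moreover $\P(|a^N|>BN^{-1/2})\le2m/B^2$, and $T_B(a)\ge t_N-C_B$ whenever
$|a|\le BN^{-1/2}$.
\end{theorem}

We now describe the limit. Define the random amplitude
\begin{equation}\label{AN}
A^N=\mathcal A_{t_N}(\mu^N_0),\qquad\text{that is,}\qquad
A^N_{k,z}=(1+o(1))\,e^{it_N\operatorname{Im}z}\,\frac{m_{k,z}}{\sqrt N}
\sum_{j=1}^N\frac{e^{-ik\cdot X^j_0}}{z+ik\cdot V^j_0}.
\end{equation}
The functions $\chi_{k,z}$, $(k,z)\in\mathcal Z$, are bounded, centred and linearly
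independent in $L^2(f)$. Up to the deterministic phases $e^{it_N\operatorname{Im}z}$, the
vector $A^N$ therefore converges in law to a non-degenerate Gaussian vector of
$\mathbb A$. In particular, $\log|A^N|$ is tight.

\begin{theorem}\label{thm:limit}
Let $\mathcal K\subset\mathbb A$ be compact, and let $s_1<T(A)$ for all $A\in\mathcal K$.
Then
\begin{equation}\label{limit}
\mathbf 1_{\{A^N\in\mathcal K\}}\sup_{0\le t\le t_N+s_1}
\dist\big(\mu^N_t,f^{A^N}_{t-t_N}\big)\longrightarrow0\quad\text{in probability.}
\end{equation}
If $T\equiv+\infty$, the indicator can be removed, and for all $s_1\in\R$ and $n\ge1$,
\begin{equation}\label{tv}
\sup_{0\le t\le t_N+s_1}\Big\|\operatorname{Law}(Y^1_t,\dots,Y^n_t)
-\E\big[(f^{A^N}_{t-t_N})^{\otimes n}\big]\Big\|_{\rm TV}\longrightarrow0.
\end{equation}
\end{theorem}

Our last result describes the onset of the instability.

\begin{cor}\label{cor:onset}
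(i) There is $\eta_0>0$ such that, for every $\eta\in(0,\eta_0)$, the random variables
\[
\inf\{t\ge0:\dist(\mu^N_t,f)>\eta\}-t_N
\]
are bounded in probability as $N\to\infty$.

(ii) Assume that $\mathcal Z=\{(k,z),(-k,\bar z)\}$ and that $T\equiv+\infty$. Let $F=f^A$
for the deterministic amplitude $A_{k,z}=|m_{k,z}|\,\|\chi_{k,z}\|_{L^2(f)}$. There are
random variables $\mathsf G_N\in\R$ and $\xi_N\in\T^d$ such that, for every $s_1\in\R$,
\[
\sup_{0\le t\le t_N+s_1}\dist\Big(\mu^N_t,\ F_{t-t_N-\mathsf G_N/(2\lambda)}
(\,\cdot+\xi_N,\cdot\,)\Big)\longrightarrow0\quad\text{in probability.}
\]
The pair $(\mathsf G_N,k\cdot\xi_N)$ converges in law to $(\mathsf G,U)$, where
$\P(\mathsf G\le x)=\exp(-e^{-x})$ and $U$ is uniform on $\T$ and independent of
$\mathsf G$.
\end{cor}

\section{The Vlasov equation near an unstable equilibrium}\label{sec:pde}

In this section we prove Proposition \ref{prop:manifold}, together with a convergence
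result that is needed for Theorem \ref{thm:limit}.

\subsection{A linear estimate with the exact growth rate}

Fix $k\ne0$. Apply Lemma \ref{lem:volterra} with $\gamma<\lambda$ so close to $\lambda$
that no zero has real part in $[\gamma,\lambda)$. If $|S|\le\sigma$, the solution of
$r=S+G_k\star r$ then satisfies
\begin{equation}\label{asym}
|r(t)|\le C\sigma\Theta(t),\qquad
r(t)=\sum_{z:\,(k,z)\in\mathcal Z}t^pe^{zt}m_{k,z}\mathcal LS(z)+\sigma\,o(\Theta(t)),
\end{equation}
uniformly in $S$ as $t\to\infty$. The choice $S=G_k$ shows that the resolvent kernel $H_k$
obeys $|H_k|\le C\Theta$. Recall that for any locally bounded $S$ the solution is
$r=S+H_k\star S$.

\begin{lem}\label{lem:linear}
There is $\delta_1>0$ with the following property. Let $n\in\{0,2\}$, let $E=E(t,x)$
satisfy $\|E_t\|_{W^{2,\infty}}\le\delta_1$, and let $w$ be locally bounded in $X^n$ and
solve\[
\partial_tw+v\cdot\nabla_xw+E\cdot\nabla_vw+(K*w)\cdot\nabla f=\Phi.
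\]
Then
\begin{equation}\label{lin}
\nm{w_t}n\le C\Theta(t)\nm{w_0}n+C\int_0^t\Theta(t-s)\big(\|E_s\|_\infty\nm{w_s}0
+\nm{\Phi_s}n\big)\,ds.
\end{equation}
If $E=\Phi=0$, then
\begin{equation}\label{lin2}
\nm{w_t-u_0^{\mathcal A_t(w_0)}}0\le o(\Theta(t))\nm{w_0}0\qquad\text{as }t\to\infty.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: reduction to finitely many modes.} For $\eta\in(0,1)$, consider the
equivalent norm
\[
[w]=\max_{|\alpha|+|\beta|\le n}\eta^{|\beta|}
\|\la v\ra^{d+2}\partial_x^\alpha\partial_v^\beta w\|_\infty.
\]
The commutator with $v\cdot\nabla_x$ turns a $v$-derivative into an $x$-derivative. Hence
integration along characteristics gives
\[
[w_t]\le[w_0]+\int_0^t\Big((2\eta+C_\eta\delta_1)[w_s]+C\|K*w_s\|_{W^{n,\infty}}
+\nm{\Phi_s}n\Big)ds.
\]
Let $P$ be a trigonometric polynomial of zero mean, with frequencies $|k|\le M$. We take
$M\ge|k|$ for all $(k,z)\in\mathcal Z$. With $\rho_k(t)=\la w_t,e^{-ik\cdot x}\ra$, we have
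\[
\|K*w\|_{W^{n,\infty}}\le C\|K-P\|_{L^1}[w]+C_P\max_{0<|k|\le M}|\rho_k|.
\]
Choose $\eta$, then $\delta_1$ and $\|K-P\|_{L^1}$, small enough. Gronwall's lemma yields
\begin{equation}\label{fewmodes}
\nm{w_t}n\le Ce^{\lambda t/2}\nm{w_0}n+C\int_0^te^{\lambda(t-s)/2}
\Big(\max_{0<|k|\le M}|\rho_k(s)|+\nm{\Phi_s}n\Big)ds.
\end{equation}

\emph{Step 2: proof of \eqref{lin}.} The function $s\mapsto\psi_{k,t-s}$ solves the free
transport equation, and $\nabla_v\psi_{k,t}=-ikt\,\psi_{k,t}$. For any finite measure $w$,
\begin{equation}\label{Gid}
\la f,(K*w)\cdot\nabla_v\psi_{k,t}\ra=G_k(t)\,\la w,e^{-ik\cdot x}\ra.
\end{equation}
Testing the equation against $\psi_{k,t-s}$, we thus find
\[
\rho_k(t)=\la w_0,\psi_{k,t}\ra+(G_k\star\rho_k)(t)+\int_0^t\big(\la w_s,E_s\cdot
\nabla_v\psi_{k,t-s}\ra+\la\Phi_s,\psi_{k,t-s}\ra\big)\,ds.
\]
The last integrand is at most $C(1+t-s)(\|E_s\|_\infty\nm{w_s}0+\nm{\Phi_s}0)$. The
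convolutions of $\Theta$ with $1+t$ and with $e^{\lambda t/2}$ are both at most $C\Theta$.
So \eqref{lin} follows from $|H_k|\le C\Theta$ and \eqref{fewmodes}.

\emph{Step 3: proof of \eqref{lin2}.} If $E=\Phi=0$, the spatial Fourier modes evolve
independently. By \eqref{fewmodes}, the part of $w_t$ with frequencies $|k|>M$ has $X^0$
norm at most $Ce^{\lambda t/2}\nm{w_0}0$. The mode $k=0$ is constant. For $0<|k|\le M$,
\[
\widehat w_t(k,v)=e^{-itk\cdot v}\widehat w_0(k,v)-\widehat K(k)\cdot\nabla f(v)
\int_0^te^{-i(t-s)k\cdot v}\rho_k(s)\,ds.
\]
We insert \eqref{asym}, where now $\mathcal LS(z)=\la w_0,\chi_{k,z}\ra$. It remains to note
that, for $\re z=\lambda$ and uniformly in $v$,
\[
\int_0^te^{-i(t-s)k\cdot v}s^pe^{zs}ds=\frac{t^pe^{zt}}{z+ik\cdot v}+o(\Theta(t)).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:small}
There are $C,\delta_0>0$ with the following property. Let $u$ solve \eqref{pert} with
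$\nm{u_0}2\le b$, and let $u^{\rm lin}$ be the solution of Lemma \ref{lem:linear} with
$E=\Phi=0$ and the same datum. Set $\eta(t)=(1+t)^{p+1}\|J-K\|_{L^1}$. As long as
$b\Theta(t)\le\delta_0$ and $\eta(t)\le\delta_0$, the solution $u$ exists and
\[
\nm{u_t}2\le Cb\Theta(t),\qquad
\nm{u_t-u_t^{\rm lin}}0\le C\big(b\Theta(t)+\eta(t)\big)\,b\Theta(t).
\]
\end{lem}

\begin{proof}
Apply \eqref{lin} to $w=u$, with $n=2$, $E=J*u$ and $\Phi=-((J-K)*u)\cdot\nabla f$. As long
as $\nm u2$ is small, we obtain
\[
\nm{u_t}2\le C_0b\Theta(t)+C\int_0^t\Theta(t-s)\big(\nm{u_s}2+\|J-K\|_{L^1}\big)
\nm{u_s}2\,ds.
\]
Now $\Theta\star\Theta^2\le C\Theta^2$ and $\Theta\star\Theta\le(1+t)^{p+1}\Theta$. For
$\delta_0$ small, a continuity argument gives $\nm{u_t}2\le2C_0b\Theta(t)$. The second
bound follows from \eqref{lin} applied to $w=u-u^{\rm lin}$, with $n=0$, $E=0$ and
$\Phi=-(J*u)\cdot\nabla_vu-((J-K)*u)\cdot\nabla f$.
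\end{proof}

\subsection{Proof of Proposition \ref{prop:manifold}}

We prove it at the same time as the following statement.

\begin{prop}\label{prop:conv}
Let $\tau_n\to\infty$, and let $u^n$ solve \eqref{pert} with a force $J_n$. Assume that
\[
\tau_n^{p+1}\|J_n-K\|_{L^1}\to0,\qquad\nm{u^n_0}2\le R/\Theta(\tau_n),\qquad
\mathcal A_{\tau_n}(u_0^n)\to A.
\]
Let $s_1<T(A)$. For large $n$, the solutions $u^n$ exist on $[0,\tau_n+s_1]$ and are
uniformly bounded in $X^2$ there, and
\[
\sup_{0\le t\le\tau_n+s_1}\nm{f+u^n_t-f^A_{t-\tau_n}}0\to0.
\]
Likewise, if $A_n\to A$, then $\sup_{s\le s_1}\nm{f^{A_n}_s-f^A_s}0\to0$.
\end{prop}

\step{Step 1: bounds for large negative times.}

Let $U^n_s=u^n_{\tau_n+s}$, and let $s_0$ satisfy $2Re^{\lambda s_0}\le\delta_0$. By Lemma
\ref{lem:small} and \eqref{lin2}, for large $n$ and for $s\le s_0$,
\begin{equation}\label{adm}
\nm{U^n_s}2\le CRe^{\lambda s},\qquad
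\limsup_n\nm{U^n_s-u^A_s}0\le CR^2e^{2\lambda s}.
\end{equation}

\step{Step 2: existence.}

Let $A\in\mathbb A$, and take $\tau_n=n$ and $J_n=K$. The $\chi_{k,z}$ are linearly
independent in $L^2(f)$. So there is a real-valued linear combination $\varphi_n$ of them
such that $u^n_0=f\varphi_n$ satisfies $\mathcal A_n(u^n_0)=A$ and
$\nm{u^n_0}2\le C|A|/\Theta(n)$. For large $n$, $f+u^n_0$ is a probability density.

By \eqref{adm} and the equation, a subsequence of $U^n$ converges locally uniformly in
$(s,y)$, and in $L^1$ for each $s$ by dominated convergence. The limit solves \eqref{pert}
with the force $K$, and \eqref{adm} with $R=C|A|$ gives \eqref{manifold}. We extend it to a
maximal solution, denoted by $f^A-f$.

\step{Step 3: convergence for large negative times, and uniqueness.}

Let $U^n$ be any sequence of solutions which satisfies \eqref{adm}, with forces $J_n\to K$
in $L^1$. We decrease $s_0$ so that $\|J_n*U^n_s\|_{W^{2,\infty}}\le\delta_1$ for
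$s\le s_0$. The difference $w=f+U^n-f^A$ solves the equation of Lemma \ref{lem:linear} with
\[
E=J_n*U^n,\qquad\Phi=-(K*w)\cdot\nabla_v(f^A-f)-((J_n-K)*U^n)\cdot\nabla_vf^A.
\]
Since $\Theta(t)\le Ce^{3\lambda t/2}$, we get for $s_-\le s\le s_0$
\[
\nm{w_s}0\le Ce^{\frac{3\lambda}2(s-s_-)}\nm{w_{s_-}}0+C\int_{s_-}^s
e^{\frac{3\lambda}2(s-s')}\big(e^{\lambda s'}\nm{w_{s'}}0+\|J_n-K\|_{L^1}\big)\,ds'.
\]
Here $\limsup_n\nm{w_{s_-}}0\le Ce^{2\lambda s_-}$. Gronwall's lemma then gives
\[
\limsup_n\sup_{s_-\le s\le s_0}\nm{w_s}0\le Ce^{\lambda s_-/2}.
\]
For $s\le s_-$ we have $\nm{w_s}0\le Ce^{\lambda s_-}$. Letting $s_-\to-\infty$, we conclude
that $\sup_{s\le s_0}\nm{w_s}0\to0$. For a constant sequence this proves uniqueness. By
\eqref{manifold}, the argument also applies to $U^n=f^{A_n}-f$.

\step{Step 4: convergence on $[s_0,s_1]$.}

As long as $\nm{w_s}1\le1$, inequality \eqref{tame} bounds $\nm{w_s}2$ uniformly in $n$,
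and \eqref{stab} shows that $\nm{w_s}0\to0$ uniformly in $s$. The interpolation inequality
$\nm w1^2\le C\nm w0\nm w2$ then gives $\nm{w_s}1\le1/2$ for large $n$. The bounds
therefore persist up to time $s_1$, which proves both propositions. \qed

\section{The mean-field limit at the breakdown time}\label{sec:particles}

\subsection{Proof of Theorem \ref{thm:track}}

Fix $\kappa\in(0,\varepsilon\lambda/4]$ such that no $D_k$ vanishes on the line
$\re z=\kappa$. Note that $\kappa\le\lambda/8$. We write $\Lambda=\Lambda_N$ and
\[
\theta(t)=\Theta(t)/\sqrt N.
\]
All times below are at most $t_N+B$, so that $\theta\le C$ and $e^{\lambda t}\le C\sqrt N$.
Constants may depend on $\kappa$ and $B$.

\step{Step 1: choice of the moments.}

Let $G^N_k$, $D^N_k$ and $H^N_k$ be defined as before, with $K_N$ in place of $K$. Then
$D^N_k\to D_k$ uniformly in $k$ and in $\{\re z>0\}$. Choose a rectangle, symmetric about
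the real axis and with its left side on $\re z=\kappa$, whose interior contains all the
zeros of the $D_k$ in $\{\re z>\kappa\}$. Call its boundary $\mathcal C$, and let $n_k$ be
the number of these zeros of $D_k$, counted with multiplicity.

For large $N$, $|D^N_k|$ is bounded from below on the part of $\{\re z\ge\kappa\}$ outside
the open rectangle, and also on $\{\re z\ge\lambda+\kappa\}$. By Rouch\'e's theorem, $D^N_k$
has exactly $n_k$ zeros inside $\mathcal C$. Lemma \ref{lem:volterra} with
$\gamma=\lambda+\kappa$ gives
\begin{equation}\label{HN}
|H^N_k(t)|\le Ce^{(\lambda+\kappa)t}.
\end{equation}

For $0\le j<n_k$, define
\[
\pi^N_{k,j}(y)=\frac1{2\pi i}\oint_{\mathcal C}\frac{z^j\chi_{k,z}(y)}{D^N_k(z)}\,dz,
\]
and define $\pi_{k,j}$ in the same way from $D_k$. There are $m=\sum_kn_k$ such functions.
They are centred for $f$, and $\pi^N_{k,j}\to\pi_{k,j}$ in $C^2_b$.

The $\pi_{k,j}$ are linearly independent in $L^2(f)$. Indeed, different values of $k$ give
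orthogonal functions. For fixed $k$ and a polynomial $q$, the integral
$\oint_{\mathcal C}q(z)D_k(z)^{-1}(z-z')^{-1}dz$, with $z'=-ik\cdot v$, equals $-2\pi i$
times the sum of the principal parts of $q/D_k$, evaluated at $z'$. If it vanishes for all
$v$, then $q/D_k$ has no pole inside $\mathcal C$. When $\deg q<n_k$, this forces $q=0$.

Since $\overline{\pi^N_{k,j}}=\pi^N_{-k,j}$, the span of the $\pi^N_{k,j}$ has a real
orthonormal basis $\varphi^N$ in $L^2(f)$. The Gram matrices converge to an invertible
matrix, so this basis is uniformly bounded in $C^2_b$.

Set $\bar a=\la\mu^N_0,\varphi^N\ra$. Then $\E|\bar a|^2=m/N$, which gives the bound on
$\P(|a^N|>BN^{-1/2})$. By orthonormality,
\begin{equation}\label{match}
\la\mu^N_0-g_0^{\bar a},\pi^N_{k,j}\ra=0\qquad\text{for all }k,j.
\end{equation}

\step{Step 2: bounds on the reference solution.}

Fix a deterministic $a\in N^{-2}\Z^m$ with $|a|\le BN^{-1/2}$. There are at most $N^{2m}$
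such points, and all constants will be uniform in $a$. Write $g=g^a=f+u$, $E=K_N*u$ and
$T=T_B(a)$. Lemma \ref{lem:small} applies until $\theta$ reaches a positive constant, and
from then on $\nm u2\le B$ up to time $T$. Hence $T\ge t_N-C_B$ and
\begin{equation}\label{ubound}
\nm{u_t}2+\|E_t\|_{W^{2,\infty}}\le C\theta(t),\qquad t\le T.
\end{equation}

Let $(x_s,v_s)_{s\le t}$ be the characteristic of $E$ which ends at $(x,v)$ at time
$t\le T$. By \eqref{ubound}, $|v_0-v|\le C$. The quantity
$\ell(s)=\sup_{s'\in[s,t]}|\partial_vv_{s'}|$ satisfies $|\partial_vx_s|\le(t-s)\ell(s)$ and
\[
\ell(s)\le1+C\int_s^te^{-\lambda(t-s')}(t-s')\ell(s')\,ds'.
\]
Thus $|\partial_vv_0|\le C$ and $|\partial_vx_0|\le Ct$. Now
$g_t(x,v)=f(v_0)(1+a\cdot\varphi^N(x_0,v_0))$ and $t|a|\le1$. So $g_t$ is a positive
probability density, and (HF) gives
\begin{equation}\label{gbound}
g_t\le Ce^{-c|v|^2},\qquad|\nabla_v\log g_t|\le C\la v\ra,\qquad t\le T.
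\end{equation}

Put $w_t=\mathbf 1_{\{|v|\le\log^2N\}}\nabla_v\log g_t$. Then $\|w_t\|_\infty\le C\log^2N$,
and $\sup_x\int(1+|w_t|^2)g_t\,dv\le Q$ for a constant $Q$. We now fix a real trigonometric
polynomial $P$ of zero mean, with frequencies $|k|\le M$, such that
\begin{equation}\label{choiceP}
8C_{\rm abs}Q\,\|K-P\|_{L^1}\le\kappa,
\end{equation}
where $C_{\rm abs}$ is the constant of Lemma \ref{lem:quad}. In the rest of the proof, $k$
ranges over $0<|k|\le M$.

\step{Step 3: the envelope and the static estimates.}

Let $\Gamma\ge1$ and $t_*=t_N-S_*$, where the constants $\Gamma$ and $S_*$ will be chosen in
Step 6. The constants $C,C_1,C_2$ below do not depend on them, while the terms $o(1)$ may.
With $\omega_0^2=\Lambda N^{\kappa/\lambda-1}$, set
\begin{gather*}
\omega_1(t)=\omega_0e^{2\kappa t},\qquad
\omega_2(t)=\omega_0^2e^{(\lambda+\kappa)t}\log N,\\
\omega(t)=\big(\omega_1(t)+\omega_2(t)\big)e^{\Gamma(t-t_*)_+},\qquad h(t)=N\omega(t)^2.
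\end{gather*}
Then, for large $N$,
\begin{equation}\label{hrange}
\omega'\ge\big(2\kappa+\Gamma\mathbf 1_{\{t>t_*\}}\big)\omega,\qquad
\Lambda N^{\kappa/\lambda}\le h(t)\le\Lambda^2N^{4\kappa/\lambda}\le\Lambda^2N^\varepsilon.
\end{equation}
We have $\Lambda\le1+\|K_N\|_{L^1}\|K_N\|_\infty\le C\|K_N\|_\infty$. So (HK) and
\eqref{hrange} show that
\begin{equation}\label{smallratios}
\frac\Lambda h+\frac{\Lambda h}N+\frac{\|K_N\|_\infty h}N+\omega\le N^{-c}.
\end{equation}

For $s\le T$ and a configuration $(y_1,\dots,y_N)$, write
$\nu=N^{-1}\sum_i\delta_{y_i}-g_s$. Call the configuration \emph{$s$-bad} if
$\max_i|v_i|\le\log^2N$ and one of the following inequalities fails, for some $k$, some
$\sigma\in[0,T]$ or some $i$:
\begin{align}
|\la\nu,E_s\psi_{k,\sigma}\ra|+|\la u_s,(K_N*\nu)\psi_{k,\sigma}\ra|
+|\la\nu,(K_N*\nu)\psi_{k,\sigma}\ra|&\le C\theta(s)\omega(s)+C\omega(s)^2,\label{S1}\\
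|\la\nu,w_se^{ik\cdot x}\ra|&\le C\omega(s),\label{S2}\\
|\la\nu,w_s\cdot((K_N-P)*\nu)\ra|&\le\kappa\,\omega(s)^2,\label{S3}\\
|(K_N*\nu)(x_i)|&\le1.\label{S4}
\end{align}
We claim that, for a suitable constant $C$,
\begin{equation}\label{static}
g_s^{\otimes N}(s\text{-bad})\le N^5e^{-2h(s)}.
\end{equation}
We use \eqref{bernstein} and Lemma \ref{lem:quad} at the level $2h(s)$. Let $J$ be $K_N$ or
$K_N-P$, and let $\|w\|_\infty\le C\log^2N$. By \eqref{smallratios}, the second term in
Lemma \ref{lem:quad} is then $o(h)$. With \eqref{choiceP}, this gives \eqref{S3}. It also
bounds the third term of \eqref{S1}, for fixed $\sigma$.

The first two terms of \eqref{S1} have the form $\la\nu,\varphi\ra$, with
\[
\varphi=E_s\psi_{k,\sigma}\qquad\text{and}\qquad
\varphi(y')=\int K_N(x-x')\psi_{k,\sigma}(y)u_s(y)\,dy.
\]
In both cases $\|\varphi\|_\infty\le C\theta(s)$, by \eqref{ubound} and
$\|K_N\|_{L^1}\le C$. These two terms, as well as \eqref{S2}, are therefore controlled by
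\eqref{bernstein}. Inequality \eqref{S4} follows from \eqref{bernstein}, applied
conditionally on $y_i$, and from \eqref{smallratios}.

Finally, when $\max_i|v_i|\le\log^2N$, the left-hand side of \eqref{S1} is $N^2$-Lipschitz
in $\sigma$. It is thus enough to consider $\sigma\in N^{-4}\Z$, and a union bound gives
\eqref{static}.

\step{Step 4: transfer to the dynamics.}

Let $\mathbf Y_t=(Y^1_t,\dots,Y^N_t)$ and $\nu_t=\mu^N_t-g_t$, and define
\[
L(t)=\log f^{\otimes N}(\mathbf Y_0)-\log g_t^{\otimes N}(\mathbf Y_t).
\]
The flow preserves the Lebesgue measure. Hence, for every Borel set $\mathcal B$ and every
real number $h$,
\begin{equation}\label{transfer}
\P\big(\mathbf Y_t\in\mathcal B,\ L(t)\le h\big)\le
e^h\int\mathbf 1_{\mathcal B}(\mathbf Y_t)\,g_t^{\otimes N}(\mathbf Y_t)\,d\mathbf Y_0
=e^hg_t^{\otimes N}(\mathcal B).
\end{equation}
Consider the random set of exceptional times
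\[
\mathcal E=\{s\le T:\ L(s)\le h(s)\text{ and }\mathbf Y_s\text{ is $s$-bad}\}.
\]
By \eqref{static} and \eqref{transfer}, its Lebesgue measure satisfies
$\E|\mathcal E|\le N^6\exp(-N^{\kappa/\lambda})$. The following three properties then hold
with overwhelming probability, simultaneously for all the points $a$ of Step 2.
\begin{itemize}
\item[(a)] $|\mathcal E|\le N^{-10}$.
\item[(b)] $|\la\nu_t,\zeta_j\ra|\le C\omega(t)$ for all $j\le N$ and all
$t\in N^{-4}\Z\cap[0,T]$ such that $L(t)\le h(t)$.
\item[(c)] $\max_i|V^i_0|\le\log N$, and $|\la\mu^N_0,\psi_{k,t}\ra|\le N^{-1/2}\log N$ for
all $k$ and all $t\le\log^2N$.
\end{itemize}
Property (a) comes from Markov's inequality, and (b) from \eqref{bernstein} and
\eqref{transfer}. Property (c) comes from (HF) and from Hoeffding's inequality on a grid of
times.

We now work on this event. We assume that $|a^N|\le BN^{-1/2}$ and take $a=a^N$; the rest
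of the argument is deterministic. Since $-\log(1+x)\le-x+x^2$ for $|x|\le1/2$,
\[
L(0)\le-Na\cdot\bar a+CN|a|^2\le C.
\]
Let $\tau$ be the largest time in $[0,T]$ such that $L\le h$ and $\max_i|V^i|\le\log^2N$ on
$[0,\tau]$. Then \eqref{S1}--\eqref{S4} hold for $\nu_s$ whenever
$s\in[0,\tau]\setminus\mathcal E$. Our aim is to show that $\tau=T$.

\step{Step 5: the low Fourier modes.}

Let $r_k(t)=\la\nu_t,e^{-ik\cdot x}\ra$. We differentiate $s\mapsto\la\nu_s,\psi_{k,t-s}\ra$
and use \eqref{Gid} for $K_N$. This gives the exact identity
\[
r_k=S_k+G^N_k\star r_k+R_k,\qquad S_k(t)=\la\nu_0,\psi_{k,t}\ra,
\]
where
\[
R_k(t)=-i\int_0^t(t-s)\,k\cdot\Big(\la\nu_s,E_s\psi_{k,t-s}\ra
+\la u_s+\nu_s,(K_N*\nu_s)\psi_{k,t-s}\ra\Big)ds.
\]
We treat the two sources separately.

Write $S_k=\bar S_k+O(N^{-2})$, where $\bar S_k(t)=\la\mu^N_0-g^{\bar a}_0,\psi_{k,t}\ra$.
We use (c) for $t\le\log^2N$ and the bound $|\bar S_k|\le2$ afterwards. This gives
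\[
|\bar S_k(t)|\le CN^{-1/2}e^{\kappa t/2}\log N\qquad\text{for all }t\ge0.
\]
By \eqref{match}, $\oint_{\mathcal C}z^j\mathcal L\bar S_k/D^N_k\,dz=0$ for $j<n_k$. The sum
of the principal parts of $\mathcal L\bar S_k/D^N_k$ inside $\mathcal C$ is thus
$O(|z|^{-n_k-1})$ at infinity. It has at most $n_k$ poles, counted with multiplicity, so it
vanishes. The last assertion of Lemma \ref{lem:volterra} therefore applies with
$\gamma=\kappa$. Together with \eqref{HN}, it gives
\[
|(S_k+H^N_k\star S_k)(t)|\le CN^{-1/2}e^{\kappa t}\log N+CN^{-2}e^{(\lambda+\kappa)t}
=o(1)\,\omega(t).
\]

For $R_k$, we use \eqref{S1} outside $\mathcal E$. On $\mathcal E$ the integrand is at most
$N^2$. By \eqref{HN} and (a), we get for $t\le\tau$
\[
|(R_k+H^N_k\star R_k)(t)|\le C\int_0^te^{(\lambda+\kappa)(t-s)}
\big(\theta(s)\omega(s)+\omega(s)^2\big)\,ds+N^{-7}.
\]
Since $\theta(s)\omega(s)\le e^{-(\lambda+2\kappa)(t-s)}\theta(t)\omega(t)$, the first term
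of the integrand contributes at most $C\theta(t)\omega(t)$. For the second one, we have
$4\kappa<\lambda$, so that
\[
\int_0^te^{(\lambda+\kappa)(t-s)}\big(\omega_1(s)^2+\omega_2(s)^2\big)\,ds
\le C\Big(\frac1{\log N}+\omega_2(t)\Big)\omega_2(t)=o(1)\,\omega(t).
\]
The factor $e^{\Gamma(t-t_*)_+}$ is bounded uniformly in $N$, so the term $\omega^2$
contributes $o(1)\omega(t)$. In conclusion,
\begin{equation}\label{modes}
\max_k|r_k(t)|\le\big(C_1\theta(t)+o(1)\big)\omega(t),\qquad t\le\tau.
\end{equation}

\step{Step 6: the likelihood ratio.}

The function $\log g$ is constant along the characteristics of $E=K_N*g$. Hence, for almost
every $t\le\tau$,
\[
L'(t)=-\sum_i(K_N*\nu_t)(X^i_t)\cdot\nabla_v\log g_t(Y^i_t)
=-N\la\mu^N_t,w_t\cdot(K_N*\nu_t)\ra.
\]
In particular $|L'|\le N^3$. As $\int\nabla_vg_t\,dv=0$, the bounds \eqref{gbound} give
$|\la g_t,w_t\cdot(K_N*\nu_t)\ra|\le N^{-10}$. Splitting $K_N=(K_N-P)+P$, we obtain
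\[
\frac{L'(t)}N\le|\la\nu_t,w_t\cdot((K_N-P)*\nu_t)\ra|
+\sum_k|\widehat P(k)|\,|r_k(t)|\,|\la\nu_t,w_te^{ik\cdot x}\ra|+N^{-10}.
\]
By \eqref{S2}, \eqref{S3} and \eqref{modes}, it follows that
\[
L'(t)\le\big(\kappa+C_2\theta(t)+o(1)\big)h(t),\qquad t\in[0,\tau]\setminus\mathcal E.
\]

We now choose $S_*\ge0$ such that $C_2e^{-\lambda S_*}\le\kappa/2$, and $\Gamma\ge1$ such that
$\Gamma\ge C_2\sup_N\theta(t_N+B)$. By \eqref{hrange},
\[
L'(t)\le\big(2\kappa+\Gamma\mathbf 1_{\{t>t_*\}}\big)h(t)\le\tfrac12h'(t),\qquad
t\in[0,\tau]\setminus\mathcal E.
\]
Integrating and using (a), we get $L(\tau)\le C+h(\tau)/2<h(\tau)$. By \eqref{ubound},
\eqref{S4}, (a) and (c), we also have $\max_i|V^i_\tau|\le C\log N<\log^2N$. By continuity,
$\tau=T$.

With \eqref{hrange}, this proves the first inequality of \eqref{track}. The functions
$t\mapsto\la\nu_t,\zeta_j\ra$ are $N^2$-Lipschitz on $[0,T]$. So (b) gives
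\[
\dist(\mu^N_t,g_t)\le C\omega(t)+CN^{-2}\le\Lambda N^{-1/2+\varepsilon},
\]
which is the second inequality. \qed

\subsection{Proof of Theorem \ref{thm:limit}}

We apply Theorem \ref{thm:track} with $\varepsilon=c_0/2$, so that
$H:=\Lambda_N^2N^\varepsilon=o(N)$. The last display of its proof, together with
\eqref{smallratios}, shows that the distance in \eqref{track} tends to zero.

\step{Step 1: the amplitude of the reference solution.}

Let $(k,z)\in\mathcal Z$. There is a polynomial $q$ of degree $n_k-1$ such that the only pole
of $q/D_k$ inside $\mathcal C$ is a simple pole at $z$. Hence $\chi_{k,z}$ is a linear
combination of the $\pi_{k,j}$. Let $\chi^N$ be the same combination of the $\pi^N_{k,j}$.
The function $\chi_{k,z}-\chi^N$ is centred for $f$ and tends to zero uniformly. By
\eqref{match},
\[
\la g_0^{a^N}-\mu^N_0,\chi_{k,z}\ra=\la g^{a^N}_0-f,\chi_{k,z}-\chi^N\ra
-\la\mu^N_0,\chi_{k,z}-\chi^N\ra+O(N^{-2}).
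\]
The right-hand side is $o(N^{-1/2})$ in $L^2(\P)$. So there is a deterministic sequence
$\eta_N\to0$ such that, with probability tending to one,
\begin{equation}\label{ampl}
|\mathcal A_{t_N}(g_0^{a^N}-f)-A^N|\le\eta_N.
\end{equation}

\step{Step 2: proof of \eqref{limit}.}

Fix $B\ge1$. Consider the deterministic pairs $(a,A)$ such that $|a|\le BN^{-1/2}$,
$A\in\mathcal K$ and $|\mathcal A_{t_N}(g^a_0-f)-A|\le\eta_N$. We claim that, uniformly over
these pairs,
\begin{equation}\label{unif}
\sup_{t\le t_N+s_1}\nm{g^a_t-f}2=O(1),\qquad
\sup_{t\le t_N+s_1}\nm{g^a_t-f^A_{t-t_N}}0\to0.
\end{equation}
Otherwise, take a sequence of pairs which violates \eqref{unif}, and extract a subsequence
along which $A$ converges in $\mathcal K$. By (HK), $t_N^{p+1}\|K_N-K\|_{L^1}\to0$. The two
assertions of Proposition \ref{prop:conv} then give a contradiction.

Hence there is $B'\ge B$ such that $T_{B'}(a)\ge t_N+s_1$ for all these pairs. Theorem
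\ref{thm:track}, applied with $B'$, together with \eqref{ampl} and \eqref{unif}, proves
\eqref{limit} on the event $\{|a^N|\le BN^{-1/2}\}$. It remains to let $B\to\infty$.

If $T\equiv+\infty$, the indicator can be removed because $A^N$ is tight. The same argument
then shows that
\begin{equation}\label{L1}
\sup_{t\le t_N+s_1}\big\|g_t^{a^N}-f^{A^N}_{t-t_N}\big\|_{L^1}\to0\quad\text{in probability.}
\end{equation}

\step{Step 3: proof of \eqref{tv}.}

Let $\delta>0$ and $t\le t_N+s_1$. For each lattice point $a$ with $|a|\le BN^{-1/2}$ and
$T_{B'}(a)\ge t_N+s_1$, let
\[
\Omega_a=\{a^N=a,\ L(t)\le H\},
\]
where $L$ is defined from $g^a$. These events are disjoint and invariant under permutations
of the labels. By Step 2, we can choose $B$ and $B'$ so that their union has probability at
least $1-\delta$ for large $N$, uniformly in $t$. We discard those with $\P(\Omega_a)<e^{-H}$,
whose total probability is at most $N^{2m}e^{-H}$.

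For the remaining ones, \eqref{transfer} shows that the conditional law of $\mathbf Y_t$ given
$\Omega_a$ is at most $e^{2H}(g_t^a)^{\otimes N}$. Its relative entropy with respect to
$(g^a_t)^{\otimes N}$ is therefore at most $2H$. Relative entropy with respect to a product
measure is superadditive. By exchangeability, the marginal of order $n$ thus has relative
entropy at most $2H/\lfloor N/n\rfloor$ with respect to $(g^a_t)^{\otimes n}$. By Pinsker's
inequality, the two measures are within $C(nH/N)^{1/2}$ in total variation. We sum over $a$,
use \eqref{L1}, and let $\delta\to0$. \qed

\subsection{Proof of Corollary \ref{cor:onset}}

\step{Step 1: proof of (i).}

For $(k,z)\in\mathcal Z$ we have $\widehat K(k)\ne0$, so $\widehat K(k)\cdot\nabla f$ does not
vanish on some open set. The linear map $A\mapsto u^A_0$ is therefore injective. As
$\mathbb A$ has finite dimension, \eqref{manifold} gives, for $|A|e^{\lambda s}\le\delta_*$,
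\[
c|A|e^{\lambda s}-C|A|^2e^{2\lambda s}\le\dist(f^A_s,f)\le C|A|e^{\lambda s}.
\]
We can thus fix $\delta\le\delta_*$ and $\eta_0>0$ such that $\dist(f^A_s,f)\ge\eta_0$
whenever $\delta/2\le|A|e^{\lambda s}\le\delta$.

For $j\in\Z$, apply \eqref{limit} with $\mathcal K=\{2^{j-1}\le|A|\le2^j\}$ and with $s_1$
given by $2^je^{\lambda s_1}=\delta$. On the event $\{A^N\in\mathcal K\}$, and outside an event
of vanishing probability, the exit time lies in $[t_N+s_1-C_\eta,\,t_N+s_1]$. We conclude
because $\log|A^N|$ is tight.

\step{Step 2: proof of (ii).}

By the uniqueness part of Proposition \ref{prop:manifold},
\[
f^A_{s+s'}(x+\xi,v)=f^{A'}_s(x,v),\qquad\text{where }A'_{k,z}=A_{k,z}e^{zs'+ik\cdot\xi}.
\]
Let $\varsigma=|m_{k,z}|\,\|\chi_{k,z}\|_{L^2(f)}$. We define $\mathsf G_N$ and choose $\xi_N$
so that
\[
\mathsf G_N=-\log\big(|A^N_{k,z}|^2/\varsigma^2\big),\qquad
A^N_{k,z}=\varsigma\exp\big(-z\mathsf G_N/(2\lambda)+ik\cdot\xi_N\big).
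\]
The convergence of the empirical measure is then a restatement of Theorem \ref{thm:limit}.

Since $\la f,\chi_{k,z}^2\ra=0$, formula \eqref{AN} shows that $A^N_{k,z}/\varsigma$ converges
in law to a standard circular complex Gaussian variable. The squared modulus of this variable
is exponential with mean one, and its argument is uniform and independent of its modulus. This
gives the limit law of $(\mathsf G_N,k\cdot\xi_N)$. \qed

\appendix

\section{Proof of Lemma \ref{lem:volterra}}\label{app:volterra}

By the Riemann--Lebesgue lemma, $D(z)\to1$ as $|z|\to\infty$ in $\{\re z\ge\gamma\}$. So $D$
has finitely many zeros in this half-plane. Let $r^+(t)$, $t\in\R$, be the sum of residues in
the statement. It is an exponential polynomial. By Cauchy's estimates for $\mathcal LS$, its
coefficients are $O(\sigma)$. Its Laplace transform is the sum $\Pi$ of the principal parts of
$\mathcal LS/D$ at the zeros under consideration.

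By Gronwall's lemma, $r$ grows at most exponentially, and $\mathcal Lr=\mathcal LS/D$ for large
$\re z$. The function $\mathcal LS/D-\Pi$ is holomorphic near the closed half-plane
$\{\re z\ge\gamma\}$ and belongs to its Hardy space $H^2$. Its $L^2$ norm on the boundary is at
most $C\sigma$. By the Paley--Wiener theorem, $r^0=r-r^+$ satisfies
\[
\|e^{-\gamma t}r^0\|_{L^2(\R_+)}\le C\sigma.
\]

Next, $r^+(t)-\int_0^\infty G(s)r^+(t-s)\,ds$ is a sum of residues of the holomorphic function
$e^{zt}\mathcal LS(z)$, so it vanishes. Consequently,
\[
r^0(t)=S(t)+(G\star r^0)(t)-\int_t^\infty G(s)r^+(t-s)\,ds.
\]
The last term is at most $\|G\|_{L^\infty}\int_{-\infty}^0|r^+|\le C\sigma$. By the
Cauchy--Schwarz inequality, the middle term is at most $C\sigma e^{\gamma t}$. This proves the
estimate. If there is no pole, then $r^+=0$ and $\Pi=0$, and the constants above depend only on
the quantities listed in the statement. \qed

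\section{Proof of Lemma \ref{lem:quad}}\label{app:quad}

We may assume that $w$ is real. Note that $Q\ge1$. Let $\phi_0(y,y')=w(y)\cdot J(x-x')$, and
centre it in both variables:
\[
\phi_1(y,y')=\phi_0(y,y')-\la g,\phi_0(y,\cdot)\ra-\la g,\phi_0(\cdot,y')\ra
+\la g\otimes g,\phi_0\ra.
\]
Let $\phi$ be the symmetrization of $\phi_1$. Then
\[
N\la\nu,w\cdot(J*\nu)\ra=\frac1N\sum_{i\ne j}\phi(Y^i,Y^j)+\frac1N\sum_i\phi(Y^i,Y^i).
\]
The spatial density of $g$ is at most $Q$, and $\|J\|_{L^1}\le\|J\|_{L^2}$. Hence the diagonal
part is at most $\|w\|_\infty(|J(0)|+3Q\|J\|_{L^2})$. Moreover,
\[
\|\phi\|_\infty\le4\|w\|_\infty\|J\|_\infty,\qquad
\|\phi\|_{L^2(g\otimes g)}\le\sup_y\|\phi(y,\cdot)\|_{L^2(g)}\le4Q\|w\|_\infty\|J\|_{L^2}.
\]
For $\alpha,\alpha'\in L^2(g)$, Young's inequality in $x$ and the Cauchy--Schwarz inequality in
$v$ give
\begin{align*}
|\la g\otimes g,\phi_0\,\alpha\otimes\alpha'\ra|
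&\le\|J\|_{L^1}\Big\|\int w\alpha g\,dv\Big\|_{L^2(dx)}\Big\|\int\alpha'g\,dv\Big\|_{L^2(dx)}\\
&\le Q\|J\|_{L^1}\|\alpha\|_{L^2(g)}\|\alpha'\|_{L^2(g)}.
\end{align*}
Centring and symmetrization do not increase the operator norm, so
$\|\phi\|_{\rm op}\le Q\|J\|_{L^1}$. The lemma now follows from Proposition \ref{prop:GLZ}. \qed

\end{document}
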